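\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}

\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Alt}{\mathsf{A}}
\newcommand{\Sym}{\mathsf{S}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Galois groups without free subgroups]{Infinite rank and infinite multiplicity for Galois groups without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a non-zero abelian variety over a field $K$ which is not algebraic over a finite field. We show that if the absolute Galois group of $K$ has no free profinite subgroup of rank two, for instance if it is prosolvable, then $A(K)$ has infinite rank, and every irreducible Galois representation occurs infinitely often in $A(K^s)\otimes\bbc$. It is enough that one non-trivial closed normal subgroup satisfy the hypothesis.

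The reason is that a single non-zero abelian variety of finite rank forces Hilbert's irreducibility theorem to hold over $K$ for closed points of every sufficiently large degree.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a field which is not \emph{locally finite}, that is, not algebraic over a finite field. Let $K^s$ be a separable closure, $G_K:=\Gal(K^s/K)$, and $A$ a non-zero abelian variety over $K$. Under any closed subgroup $H$ of $G_K$, the space $V_A:=A(K^s)\otimes\bbc$ is a direct sum of irreducible representations with finite image. The multiplicity of the trivial representation is the rank of $A$ over the fixed field of $H$.

In \cite{IL-open}, Im and Larsen considered an elliptic curve over a number field and a single automorphism $\sigma$, and asked whether every eigenvalue of $\sigma$ on $V_A$ has infinite multiplicity. Behind this question lies the conjecture of Larsen \cite{La,IL-survey} that $A(K)$ has infinite rank whenever $G_K$ is topologically finitely generated. Frey and Jarden \cite{FyJ} had proved infinite rank over the fixed field of almost every finite tuple in the Galois group of an infinite finitely generated field.

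Two conditions on $G_K$ have been shown in the literature to give infinite rank for \emph{all} $A$. One is that $G_K$ be procyclic, in characteristic different from $2$ \cite{IL-cyclic}. The other is that $G_K$ be a pro-$p$ group: then $K$ is ample \cite{CT,Ja}, and the theorem of Fehm and Petersen \cite{FP1,FP2} applies. For arbitrary finitely generated groups there are results for special $A$, notably for Jacobians of split hyperelliptic curves \cite{IL-HJ} and for all elliptic curves in characteristic zero \cite{IL-new}. These depend on a hyperelliptic curve in $A$, and a very general complex abelian variety of dimension at least $3$ has none \cite{Pi}. For related conjectures on ample fields, see \cite{JK} and the recent paper of Johnson \cite{Joh}, which includes results on Jacobians and on curves of small genus.

This leaves the following questions.

\begin{question}\label{q:rank}
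Which conditions on $G_K$ force every non-zero abelian variety over $K$ to have infinite rank?
\end{question}

\begin{question}\label{q:mult}
Under those conditions, does every irreducible representation of $G_K$ have infinite multiplicity in $V_A$?
\end{question}

\begin{question}\label{q:hilbert}
If some $A$ has finite rank over $K$, how much of Hilbert's irreducibility theorem must hold over $K$?
\end{question}

Our answer to Question~\ref{q:rank} is Theorem~\ref{thm:rank}: \emph{if $G_K$, or any one non-trivial closed normal subgroup of $G_K$, does not contain the free profinite group $\widehat F_2$, then the rank of $A(K)$ is the cardinality $|K|$.} There is no restriction on the dimension, the characteristic, or the number of generators. The theorem covers all prosolvable groups, all groups which fail to have some finite group as a subquotient, and all groups with non-trivial center or Frattini subgroup. In each case Question~\ref{q:mult} has an affirmative answer (Theorem~\ref{thm:mult}). We do not prove Larsen's conjecture in full. In particular, our results say nothing when $G_K$ is itself free of rank at least $2$.

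Both theorems come from an answer to Question~\ref{q:hilbert}, Theorem~\ref{thm:hilbert}, of which the following is a special case. \emph{If $A(K)$ has finite rank and $f(T,X)\in K[T,X]$ is irreducible and is separable of positive degree in $X$, then for every sufficiently large $n$ there is an element $t\in K^s$ of degree $n$ such that $f(t,X)$ is irreducible over $K(t)$.}

As in \cite{Im,IL-cyclic}, we obtain $K$-points of $A$ by summing over Galois orbits in a divisor which moves in a rational family. The sum over the whole divisor is constant, so what is needed is a reason for the divisor to break up over $K$. In those papers the reason is that an even permutation of an even number of letters is not transitive. Here the divisor is the inverse image, under an arbitrary Galois cover, of a member of a complete linear system. It breaks up whenever a decomposition group is smaller than the group of the cover. The main task, carried out in \S\ref{sec:indep}, is to map a pull-back of the given cover to $A$ in such a way that every such splitting produces a new point.

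\section{Independent points}\label{sec:indep}

In this section, starting from a Galois cover, we construct a rational family of finite sets of points of $A$ with as few linear relations as possible. We work over a field $k$ which is not locally finite, and $A$ is a non-zero abelian variety over $k$.

We use the following result \cite[Prop.~1.1]{GJ}.
\begin{itemize}
\item[(T)] \emph{An abelian variety over an infinite finitely generated field has only finitely many torsion points of degree less than any given bound.}
\end{itemize}
It implies that $A(k^s)$ has a point of infinite order. Indeed, $A$ is defined over an infinite finitely generated subfield of $k$, and an \'etale map from an open subset of $A$ to affine space gives infinitely many separable points of bounded degree over that subfield.

Fix a smooth, affine, geometrically irreducible $k$-variety $Y$ of positive dimension, a point $y_0\in Y(k)$, and a connected finite \'etale Galois cover $X\to Y$ with group $\Gamma$. Let $X_1,\ldots,X_r$ be the components of $X_{k^s}$. They are disjoint and geometrically irreducible, and each maps onto $Y_{k^s}$.

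\begin{prop}\label{prop:curve}
There exist a smooth geometrically irreducible curve $C/k$, a point $c_0\in C(k)$, a non-constant $k$-morphism $C\to Y$, and a $k$-morphism $\phi$ from $D:=C\times_Y X$ to $A$, such that for every $j$:
\begin{enumerate}
\item[(i)] the inverse image $D_j$ of $X_j$ in $D_{k^s}$ is geometrically irreducible;
\item[(ii)] if the integers $a_\gamma$, $\gamma\in\Gamma$, are not all zero, then the morphism $x\mapsto\sum_\gamma a_\gamma\phi(\gamma x)$ is non-constant on $D_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z\to Y$ be the Weil restriction of $A\times X$ along $X\to Y$. Concretely, $Z=(X\times A^\Gamma)/\Gamma$, and a geometric point $z$ of $Z$ above $y$ is an $A$-valued function on the fiber of $X$ above $y$. Evaluation gives a $k$-morphism
$$\phi\colon Z\times_Y X\to A,\qquad \phi(z,\xi)=z(\xi).$$
Since $Z\to Y$ is an abelian scheme, the quasi-projective variety $Z$ is smooth and geometrically irreducible, and each $Z\times_Y X_j$ is geometrically irreducible.

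Choose $Q\in A(k^s)$ of infinite order. Let $c_0\in Z(k)$ be the zero function above $y_0$. For each $\xi\in X(k^s)$ above $y_0$, let $z_\xi\in Z(k^s)$ be the function with value $Q$ at $\xi$ and $0$ elsewhere. Let $\Xi\subset Z(k^s)$ be a finite $G_k$-stable set containing $c_0$, all the $z_\xi$, and a point not lying above $y_0$. We regard $\Xi$ as a closed subscheme of $Z$, \'etale over $k$.

We now cut $Z$ down to a curve through $\Xi$. Bertini's theorems \cite[Th.~6.10, Cor.~6.11]{Jou} say that, under a morphism from a smooth geometrically irreducible variety to projective space, the inverse image of a general hyperplane is smooth if the morphism is unramified, and geometrically irreducible if the image has dimension at least $2$. Fix a projective embedding of $Z$. For large $e$, the forms of degree $e$ vanishing on $\Xi$ define an immersion of $Z\setminus\Xi$ and span the cotangent space at each point of $\Xi$. A general such form therefore cuts out a smooth subvariety of codimension one, containing $\Xi$, whose inverse image in each $Z\times_Y X_j$ is geometrically irreducible. (The finitely many points above $\Xi$ contribute no components, as the inverse image is smooth of pure positive dimension.) Since $k$ is infinite, the form can be chosen over $k$. Repeating this as long as the dimension is at least $2$, we arrive at a smooth geometrically irreducible curve $C\supset\Xi$ satisfying (i). By the choice of $\Xi$, the map $C\to Y$ is non-constant.

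For (ii), suppose $a_\delta\neq0$, and choose $\xi\in X_j(k^s)$ above $y_0$. Both $(c_0,\xi)$ and $(z_{\delta\xi},\xi)$ lie on $D_j$. The morphism in (ii) has value $0$ at the first and $a_\delta Q\neq 0$ at the second.
\end{proof}

Fix such data, and write $\pi\colon D\to C$ for the projection. Let $\overline C$ be an integral projective curve containing $C$ as an open subset. It is geometrically integral, though possibly singular. There is an integer $n_0\ge2$ such that $\mathcal O_{\overline C}(nc_0)$ is very ample for all $n\ge n_0$.

Fix $n\ge n_0$. Let $P$ be the projective space $|nc_0|$, and let $T\subset P$ be the open subset of divisors consisting of $n$ distinct geometric points of $C$. It is non-empty by Bertini's theorem. The variety
$$I:=\{(t,x)\in T\times D\mid \pi(x)\in t\}$$
is finite \'etale of degree $n|\Gamma|$ over $T$. If $t$ is a point of $T$ with values in a separably closed extension of $k^s$, we write $\Omega_t$ for the fiber of $I$ above $t$, viewed as a set of points of $D$, and we put $\Omega_{t,j}:=\Omega_t\cap D_j$.

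\begin{prop}\label{prop:generic}
Let $F$ be the function field of $P_{k^s}$, and let $\tau\in T(F)\subset T(F^s)$ be the generic point.
\begin{enumerate}
\item[(i)] The orbits of $G_F$ on $\Omega_\tau$ are the sets $\Omega_{\tau,j}$, and the $n$ points of the divisor $\tau$ have distinct images in $Y$.
\item[(ii)] If $a\colon\Omega_\tau\to\bbz$ satisfies $\sum_x a(x)\phi(x)\in A(k^s)$, then $a$ is constant on each $\Omega_{\tau,j}$.
\end{enumerate}
\end{prop}

\begin{proof}
We drop the subscript $\tau$. The first step is the incidence argument familiar from the uniform position theorem \cite[Ch.~III, \S1]{ACGH}. Two distinct points of $C$ impose independent conditions on a very ample linear system. Hence, for all $j$ and $l$,
$$\{(t,x,x')\in P_{k^s}\times D_j\times D_l\mid \pi(x)\neq\pi(x'),\ \pi(x)\in t,\ \pi(x')\in t\}$$
is a projective bundle over a dense open subset of $D_j\times D_l$, and so is irreducible. It follows that $G_F$ is transitive on the non-empty set
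\begin{equation}\label{pairs}
\{(x,x')\in\Omega_j\times\Omega_l\mid \pi(x)\neq\pi(x')\},
\end{equation}
and that each pair in this set is a generic point of $D_j\times D_l$ over $k^s$. As $C\to Y$ is non-constant, this proves (i).

Let $M$ be the $G_F$-module $(A(F^s)/A(k^s))\otimes\bbq$, and write $[x]\in M$ for the class of $\phi(x)$. Every rational map from projective space to an abelian variety is constant, so $A(F)=A(k^s)$. Therefore
\begin{equation}\label{trace}
\sum_{x\in\Omega_j}[x]=0\qquad(1\le j\le r).
\end{equation}

Let $\Phi=\Gamma x_0\subset\Omega$ be a fiber of $\pi$. Since $x_0$ is a generic point of some $D_j$, Proposition~\ref{prop:curve}(ii) shows that the classes $[x]$, $x\in\Phi$, are linearly independent. The stabilizer $S$ of $x_0$ in $G_F$ fixes $\Phi$ pointwise, because $\Gamma$ acts by $k$-morphisms. By the transitivity of $G_F$ on (\ref{pairs}), $S$ is transitive on each $\Omega_j\setminus\Phi$.

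Now suppose $\sum_x a(x)[x]=0$, and let $b_j\in\bbq$ be the mean value of $a$ on $\Omega_j\setminus\Phi$. Averaging the relation over the finite group of permutations induced by $S$, we obtain
$$\sum_{x\in\Phi}a(x)[x]+\sum_j b_j\sum_{x\in\Omega_j\setminus\Phi}[x]=0.$$
By (\ref{trace}), this can be rewritten as
$$\sum_j\ \sum_{x\in\Phi\cap\Omega_j}(a(x)-b_j)[x]=0.$$
Thus $a=b_j$ on $\Phi\cap\Omega_j$. It follows that $b_j$ is also the mean value of $a$ on all of $\Omega_j$, and so does not depend on $\Phi$. Since $\Phi$ was an arbitrary fiber, (ii) follows.
\end{proof}

By (i), we may shrink $T$ so that the $n$ points of \emph{every} divisor in $T$ have distinct images in $Y$. We do so from now on.

\section{Irreducible fibers}

In this section, we answer Question~\ref{q:hilbert}. We keep the notation of \S\ref{sec:indep} and call a subset of $\Omega_t$ \emph{saturated} if it is a union of some of the $\Omega_{t,j}$. We need points $t$ with the following property.
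\begin{itemize}
\item[$(*)$] \emph{If $E\subset\Omega_t$ and a positive multiple of $\sum_{x\in E}\phi(x)$ lies in $A(k)$, then $E$ is saturated.}
\end{itemize}
By Proposition~\ref{prop:generic}(ii), any point of $T$ which is generic over $k$ satisfies $(*)$. To specialize, we combine (T) with Hilbert irreducibility, in the manner of \cite{GJ} and \cite[\S2]{IL-survey}.

\begin{prop}\label{prop:special}
If $k$ is finitely generated, then some $t\in T(k)$ satisfies $(*)$.
\end{prop}

\begin{proof}
Let $W\to T$ be a connected finite \'etale Galois cover, with group $\Pi$, over which $I$ splits completely. The $T$-morphisms $W\to I$, followed by projection to $D$, form a set $\mathcal S$ of $k$-morphisms $W\to D$. For every geometric point $w$ above $t$, the map $s\mapsto s(w)$ is a bijection $\mathcal S\to\Omega_t$. The group $\Pi$ acts on $\mathcal S$ by composition on the right.

Fix a component $W^0$ of $W_{k^s}$, with stabilizer $\Pi^0\subset\Pi$, and let $\mathcal S_j$ be the set of $s\in\mathcal S$ mapping $W^0$ into $D_j$. By Proposition~\ref{prop:generic}(i), the $\mathcal S_j$ are the orbits of $\Pi^0$.

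For each $E\subset\mathcal S$ which is not a union of these orbits, choose $g_E\in\Pi^0$ with $Eg_E\neq E$, and define a $k$-morphism $\psi_E\colon W\to A$ by
$$\psi_E(w):=\sum_{s\in E}\bigl(\phi(s(g_Ew))-\phi(s(w))\bigr).$$
The difference of the characteristic functions of $Eg_E$ and $E$ is non-zero and has sum zero on each $\mathcal S_j$. It is therefore non-constant on some $\mathcal S_j$. By Proposition~\ref{prop:generic}(ii), $\psi_E$ is non-constant on $W^0$.

By (T), the set $\Theta$ of torsion points in $A(k^s)$ of degree at most $|\Pi|$ is finite. So for each $E$, the image of $W^0\cap\psi_E^{-1}(\Theta)$ in $T$ is a proper closed subset. Infinite finitely generated fields are Hilbertian \cite[Th.~13.4.2]{FJ}, so we can choose $t\in T(k)$, outside these finitely many subsets, whose fiber in $W$ is irreducible.

Let $w\in W^0(k^s)$ lie above $t$. Every non-saturated subset of $\Omega_t$ is $\{s(w)\mid s\in E\}$ for some $E$ as above. Put $R:=\sum_{s\in E}\phi(s(w))$. By irreducibility, some $\sigma\in G_k$ satisfies $\sigma(w)=g_Ew$, and then
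$$\sigma(R)-R=\psi_E(w).$$
This point has degree at most $|\Pi|$ and is not in $\Theta$, so it has infinite order. Hence no positive multiple of $R$ is fixed by $\sigma$.
\end{proof}

\begin{thm}\label{thm:hilbert}
Let $K$ be a field which is not locally finite, and suppose that some non-zero abelian variety $A/K$ has finite rank, or more generally rank less than $|K|$. Let $Y$ be a smooth irreducible $K$-variety of positive dimension with a $K$-point, and let $X\to Y$ be a finite \'etale cover with $X$ irreducible. Then for every sufficiently large $n$ there is a closed point $y\in Y$, with $K(y)/K$ separable of degree $n$, whose fiber in $X$ is irreducible.
\end{thm}

\begin{proof}
The $K$-point $y_0$ makes $Y$ geometrically irreducible. Replacing $Y$ by an affine neighborhood of $y_0$ and $X$ by its Galois closure, we may assume that $Y$ is affine and that the cover is Galois.

Choose a subfield $k\subset K$, not locally finite, over which $A$, $Y$, $y_0$, the cover and its automorphisms are defined, as well as a maximal linearly independent subset of $A(K)$. Then $A(K)/A(k)$ is a torsion group. If $K$ is countable, the rank is finite, and we take $k$ finitely generated. If $K$ is uncountable, we take $|k|<|K|$. We regard $k^s$ as a subfield of $K^s$, apply the constructions of \S\ref{sec:indep} over $k$, and fix $n\ge n_0$.

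There is a point $t\in T(K)$ satisfying $(*)$. In the countable case this is Proposition~\ref{prop:special}. In the uncountable case $K/k$ has infinite transcendence degree, so $T(K)$ contains a point which is generic over $k$.

The group $G_K$ acts on $\Omega_t\subset D(K^s)$. Let $E$ be an orbit. Then $\sum_{x\in E}\phi(x)$ lies in $A(K)$, so a positive multiple of it lies in $A(k)$. By $(*)$, $E$ contains some $\Omega_{t,j}$. As $X$ is irreducible over $K$, the group $G_K$ permutes the $X_j$ transitively, and hence also the $D_j$. Therefore $E=\Omega_t$.

The $n$ points of the divisor $t$ have distinct images in $Y(K^s)$, and $\Omega_t$ maps bijectively and $G_K$-equivariantly onto the set of points of $X$ above these images. Since $G_K$ is transitive on $\Omega_t$, the images form a single closed point of degree $n$, and its fiber is a single closed point.
\end{proof}

\section{Free subgroups and infinite rank}

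In this section, we translate Theorem~\ref{thm:hilbert} into group theory. Homomorphisms of profinite groups are understood to be continuous. In the next two propositions, $K$ is a field, not locally finite, over which some non-zero abelian variety has rank less than $|K|$.

\begin{prop}\label{prop:embed}
Let $L/K$ be a finite Galois extension with group $\Delta$, and let $\Gamma\to\Delta$ be a split surjection of finite groups. For every sufficiently large $n$ there are an open subgroup $U\subset G_K$ of index $n$ and a surjection $\beta\colon U\to\Gamma$ lifting the restriction map $U\to\Delta$.
\end{prop}

\begin{proof}
Let $X$ be the open subset of $\Spec L[x_\gamma:\gamma\in\Gamma]$ on which the coordinates are pairwise distinct. It is a smooth irreducible affine $K$-variety. Let $\Gamma$ act on the variables by translation and on $L$ through $\Delta$. The action on $X$ is free, so $X\to Y:=X/\Gamma$ is a finite \'etale Galois cover of a smooth irreducible $K$-variety. Use the splitting to view $\Delta$ as a subgroup of $\Gamma$. By Hilbert's Theorem 90, $X/\Delta$ is a non-empty open subset of an affine space over $K$. It therefore has a $K$-point, and so does $Y$.

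For large $n$, Theorem~\ref{thm:hilbert} gives a separable closed point $y\in Y$ of degree $n$ with a single point $x$ above it. Then $K(x)/K(y)$ is Galois with group $\Gamma$, and $\Gamma$ acts on $L\subset K(x)$ through $\Delta$. Embed $K(x)$ in $K^s$ over $L$ and take $U:=G_{K(y)}$.
\end{proof}

To reach normal subgroups we use wreath products, an idea borrowed from the theory of Hilbertian fields \cite{Ha}.

\begin{prop}\label{prop:free}
Every non-trivial closed normal subgroup $N$ of $G_K$ has a closed subgroup isomorphic to $\widehat F_2$.
\end{prop}

\begin{proof}
We first claim that for every finite group $B$ and every open normal subgroup $M$ of $G_K$, there are an open subgroup $N'\subset N$ and a homomorphism $\theta\colon N'\to B$ such that the resulting map
$$N'\to B\times N/(N\cap M)$$
is surjective.

Shrinking $M$, we may assume that the image $\Delta_N$ of $N$ in $\Delta:=G_K/M$ is non-trivial. Embed $B$ in an alternating group $\Alt_m$ with $m\ge5$, and let $\Gamma:=\Alt_m^\Delta\rtimes\Delta$ be the regular wreath product. Apply Proposition~\ref{prop:embed} with $n$ prime to $|\Delta|$. As $N$ is normal, $[N:N\cap U]=[NU:U]$ divides $n$. The index in $\Delta_N$ of the image of $N\cap U$ thus divides both $n$ and $|\Delta|$, so this image is $\Delta_N$.

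The group $\Alt_m^\Delta$ is a minimal normal subgroup of $\Gamma$, since its factors are non-abelian simple groups which $\Gamma$ permutes transitively. The normal subgroup $\beta(N\cap U)$ must therefore contain it or centralize it. The latter is impossible, because $\Delta_N$ permutes the factors non-trivially. Hence
$$\beta(N\cap U)=\Alt_m^\Delta\rtimes\Delta_N.$$
This group contains $B\times\Delta_N$, with $B$ embedded diagonally. We take $N'$ to be the inverse image of $B\times\Delta_N$ in $N\cap U$, and the claim follows.

Next we construct open subgroups $N=N_1\supset N_2\supset\cdots$ of $N$ and compatible surjections $p_i\colon N_i\to\Sym_1\times\cdots\times\Sym_i$ onto products of symmetric groups. Given $p_i$, choose $M$ with $N\cap M\subset\ker p_i$, apply the claim with $B=\Sym_{i+1}$, and put
$$N_{i+1}:=N_i\cap N',\qquad p_{i+1}:=(p_i,\theta).$$
For $u\in N_i$ and $b\in B$, the claim gives $u'\in N'\cap u(N\cap M)$ with $\theta(u')=b$. Then $u'\in N_{i+1}$ and $p_i(u')=p_i(u)$, so $p_{i+1}$ is surjective.

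By compactness, $\bigcap_iN_i$ maps onto $\prod_i\Sym_i$. The group $\widehat F_2$ has only countably many open normal subgroups, so it embeds in this product. Lifting the images of its two generators, we obtain an injective homomorphism $\widehat F_2\to N$.
\end{proof}

\begin{thm}\label{thm:rank}
Let $K$ be a field which is not locally finite. Suppose that $G=G_K$ satisfies one of the following conditions:
\begin{enumerate}
\item[(a)] $G$ has no closed subgroup isomorphic to $\widehat F_2$;
\item[(b)] some non-trivial closed normal subgroup of $G$ has no closed subgroup isomorphic to $\widehat F_2$;
\item[(c)] there is a finite group $\Gamma$ such that, for infinitely many $n$, no open subgroup of index $n$ in $G$ maps onto $\Gamma$.
\end{enumerate}
Then every non-zero abelian variety over $K$ has rank $|K|$. In particular, this is so if $G_K$ is prosolvable.
\end{thm}

\begin{proof}
The rank is at most $|K|$. Suppose it is smaller for some non-zero abelian variety. Proposition~\ref{prop:embed} with $L=K$ shows that (c) fails and that $G_K\neq1$. Proposition~\ref{prop:free} then shows that (a) and (b) fail.
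\end{proof}

\begin{remark}
Groups satisfying (b) can be very large. Let $L\neq K^s$ be any Galois extension of $K$, finite or not, and let $H$ be the normalizer in $G_K$ of a non-trivial Sylow subgroup of $G_L$. Then $H$ satisfies (b), and by the Frattini argument it maps onto $\Gal(L/K)$. Thus any family of elements of $G_K$ can be modified, without changing its action on $L$, so that every non-zero $A/K$ has infinite rank over its fixed field.
\end{remark}

\section{Multiplicities}

In this section, we answer Question~\ref{q:mult} and return to eigenvalues. Because Theorem~\ref{thm:rank} holds in every dimension, it can be applied to all twists of powers of $A$.

\begin{thm}\label{thm:mult}
Let $A$ be a non-zero abelian variety over a field $K$ which is not locally finite. Let $H$ be a closed subgroup of $G_K$ satisfying one of the conditions of Theorem~\ref{thm:rank}. Then every continuous irreducible complex representation $\rho$ of $H$ occurs in $V_A$ with multiplicity $|K|$.
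\end{thm}

\begin{proof}
Replacing $K$ by the fixed field of $H$, we may assume $H=G_K$. Choose an irreducible rational representation of a finite quotient of $H$ whose complexification contains $\rho$, and let $\Lambda$ be an $H$-stable lattice in it. By Galois descent there is an abelian variety $A'/K$, a twist of $A^{\operatorname{rank}\Lambda}$, such that $A'(K^s)=\Hom(\Lambda,A(K^s))$ as $H$-modules; see \cite{MRS}. By Theorem~\ref{thm:rank}, the space
$$A'(K)\otimes\bbq=\Hom_H\bigl(\Lambda\otimes\bbq,\,A(K^s)\otimes\bbq\bigr)$$
has dimension $|K|$. So $\Lambda\otimes\bbq$ has multiplicity $|K|$ in $A(K^s)\otimes\bbq$, and $\rho$ has multiplicity at least $|K|$ in $V_A$. Since $\dim V_A\le|K|$, equality holds.
\end{proof}

Following \cite{IL-open}, let $\Sigma_\zeta$ be the set of $\sigma\in G_K$ having the root of unity $\zeta$ as an eigenvalue of infinite multiplicity on $V_A$. The procyclic case of the theorem settles the four questions of that paper, the first three positively and the last negatively. In characteristic different from $2$, this case can also be obtained by applying the same twist to the main theorem of \cite{IL-cyclic}.

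\begin{cor}
Every eigenvalue of every $\sigma\in G_K$ on $V_A$ has infinite multiplicity. If $\zeta$ has order $m$, then $\sigma\in\Sigma_\zeta$ if and only if $m$ divides the order of $\sigma|_L$ for some finite Galois extension $L/K$. The set $\Sigma_\zeta$ is open and independent of $A$, and it is dense if $K$ is finitely generated. The intersection of all the $\Sigma_\zeta$ has empty interior.
\end{cor}

\begin{proof}
Let $H$ be the closure of $\langle\sigma\rangle$. The divisibility condition says that some continuous character of $H$ sends $\sigma$ to $\zeta$. This is necessary for $\zeta$ to be an eigenvalue, and by Theorem~\ref{thm:mult} it is sufficient for infinite multiplicity. The condition is open and does not involve $A$.

Now fix a finite Galois extension $L/K$. If $K$ is finitely generated, Hilbert irreducibility provides an $\Sym_m$-extension linearly disjoint from $L$, so every element of $\Gal(L/K)$ lifts to $\Sigma_\zeta$. This proves density. Finally, let $\ell$ be a prime not dividing $[L:K]$. The prime-to-$\ell$ part of $\sigma$ in $H$ agrees with $\sigma$ on $L$ and has no eigenvalue of order $\ell$. So no neighborhood of $\sigma$ lies in all the $\Sigma_\zeta$.
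\end{proof}

An open subgroup of index $n$ in a profinite group with $d$ generators is generated by $n(d-1)+1$ elements. The remaining cases of Larsen's conjecture would therefore follow from a strong enough bound for $n$ in Proposition~\ref{prop:embed}, which our construction does not provide.

\begin{question}
Suppose $K$ is not locally finite and some non-zero abelian variety over $K$ has finite rank. Is $(\bbz/2\bbz)^r$ a quotient of an open subgroup of $G_K$ of index $o(r)$ as $r\to\infty$?
\end{question}

\end{document}
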